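\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Rational points on the intersection of a cubic and a quadric in $22$ variables}
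\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hasse principle, weak approximation and the expected asymptotic formula for every smooth complete intersection $X\subset\PP^{n-1}_\QQ$ of a cubic and a quadric with $n\geq 22$. If the quadric is smooth, then $n\geq 21$ suffices. The main tool is an optimal average bound for approximate kernels of Hessian matrices, valid for every modulus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C,Q\in\ZZ[x_1,\dots,x_n]$ be a cubic and a quadratic form. Suppose that they define a smooth complete intersection $X\subset\PP^{n-1}_\QQ$, so that $\nabla C$ and $\nabla Q$ are linearly independent at every non-zero complex zero of the pair. A conjecture of Colliot-Th\'el\`ene predicts that $X$ satisfies the Hasse principle and weak approximation once $n\geq6$. The conjectures of Manin and Peyre \cite{Pey} predict the number of rational points of bounded height.

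The circle method expresses a smoothed count of these points as
\begin{equation}\label{eq:circle}
\int_0^1\!\!\int_0^1 S(\alpha,\beta)\,d\alpha\,d\beta,
\end{equation}
where $S$ is an exponential sum of length $P$ with phase $\alpha C+\beta Q$. The expected size of \eqref{eq:circle} is $P^{n-5}$. Two losses occur when $S$ is estimated by differencing. First, differencing twice removes $Q$ altogether, so the integral over $\beta$ is wasted. Second, one is led to congruences $M(\h)\y\equiv\0\pmod q$, where $M(\h)$ is the Hessian matrix of $C$. The classical treatment shrinks $\h$ and $\y$ until these congruences become equations, and this discards much of the saving that $q$ should provide.

Our aim is to reduce both losses. We difference once, integrate over the whole circle in $\beta$, and count the solutions of the resulting congruences directly.

Let us recall what is known. The general theorem of Browning and Heath-Brown \cite{BH17}, which extends Birch's work \cite{Bir} to forms of differing degrees, applies to $X$ when $n\geq37$. Browning, Dietmann and Heath-Brown \cite{BDH} proved the Hasse principle for $n\geq29$. Molla \cite{Mol}, developing the nested $\delta$-method of Munshi \cite{Mun}, obtained an asymptotic formula and weak approximation for $n\geq28$. The recent preprint \cite{LS} proves the Hasse principle for $n>26$. Over $\FF_q(t)$, in characteristic greater than $3$, Glas \cite{Gla} treats $n\geq26$.

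Fewer variables suffice for special forms. Theorin Johansson \cite{TJ} handles $n\geq21$ when both forms are non-singular and $C$ is diagonal. Wooley \cite{Woo} handles $n\geq11$ for suitable pairs of diagonal forms. If $Q$ vanishes on a large rational subspace, one can also appeal to results on a single cubic form, but this gives nothing when $Q$ has signature $(n-2,2)$, say.

\subsection{Main results}
We first state the counting result on which the paper rests. Let $m\geq s$, and let $M(\h)$ be a symmetric $m\times m$ matrix of integral linear forms in $\h=(h_1,\dots,h_s)$. We call $M$ \emph{regular} if there are no non-zero $\h\in\CC^s$ and $\z\in\CC^m$ such that
\[
M(\h)\z=\0\qquad\text{and}\qquad \z^tM(\bt)\z=0\quad\text{for all }\bt\in\CC^s.
\]
The Hessian of a non-singular cubic form is an example.

Fix a constant $c\geq1$. Given a positive integer $q$ and reals $W,Y\geq1$, let $\nu(\h;q,W,Y)$ be the number of $\y\in\ZZ^s$ for which there exist $\z\in\ZZ^m$ and $\w\in\RR^m$, both having $\y$ as their first $s$ coordinates, with
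\begin{equation}\label{eq:nu}
M(\h)\z\equiv\0\pmod q,\qquad |\w|\leq cY,\qquad |M(\h)\w|\leq c|\h|Y/W .
\end{equation}

\begin{theorem}\label{thm:kernel}
Let $M$ be regular, let $H\geq1$, and suppose that $Y\leq c\min\{qW,H^2\}$. Then for any $\ve>0$,
\[
\sum_{\substack{\h\in\ZZ^s\text{ primitive}\\ H/2<|\h|\leq H}}\nu(\h;q,W,Y)^{1/2}\ll_{M,c,\ve}H^s(qWH)^\ve .
\]
\end{theorem}

Since $\y=\0$ is always counted, the bound is optimal up to the last factor. For square-free $q$ and $W=1$, estimates of this kind come from counting points on varieties modulo primes, as in Browning and Heath-Brown's work on quartics \cite{BH09}. The point of Theorem \ref{thm:kernel} is that it covers arbitrary prime powers and the real place as well, even when $q$ is much larger than $H$. The proof reveals $\h$ one digit at a time. At each digit, regularity shows that a kernel of dimension $\kappa$ imposes $\kappa$ independent conditions.

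We turn to the application. Let $f,g\in\ZZ[x_1,\dots,x_n]$ be polynomials with leading forms $C$ and $Q$. Given a smooth function $\omega$ with compact support in $\RR^n\setminus\{\0\}$, put
\[
N(P)=\sum_{\substack{\x\in\ZZ^n\\ f(\x)=g(\x)=0}}\omega(\x/P).
\]
The local densities are
\begin{align*}
\sigma_p&=\lim_{k\to\infty}p^{-k(n-2)}\#\{\x\bmod p^k: f(\x)\equiv g(\x)\equiv0\bmod p^k\},\\
\sigma_\infty(\omega)&=\lim_{\eta\to0}(2\eta)^{-2}\int_{|C(\x)|,|Q(\x)|\leq\eta}\omega(\x)\,d\x .
\end{align*}

\begin{theorem}\label{thm:count}
Suppose that $X$ is smooth, that $X(\RR)\neq\emptyset$, and that $\rank Q\geq21$. Then $\mathfrak S=\prod_p\sigma_p$ converges absolutely, and for any $\ve>0$,
\[
N(P)=\mathfrak S\,\sigma_\infty(\omega)P^{n-5}+O\big(P^{n-5-1/80+\ve}\big).
\]
\end{theorem}

Smoothness of $X$ forces $\rank Q\geq n-1$. Indeed, a two-dimensional kernel would contain a non-zero complex zero of $C$, and this would be a singular point of $X$. We therefore have the following consequence.

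\begin{corollary}\label{cor}
Let $X\subset\PP_\QQ^{n-1}$ be a smooth complete intersection of a cubic and a quadric. Suppose that $n\geq22$, or that $n=21$ and the quadric is smooth. Then $X$ satisfies the Hasse principle and weak approximation. If $X$ is everywhere locally soluble, the number of its rational points of height at most $B$ is asymptotic to $c_XB^{n-5}$, where $c_X>0$ is the expected product of local densities. If $n\geq23$, then $X(\QQ)\neq\emptyset$ if and only if $X(\RR)\neq\emptyset$.
\end{corollary}

The proof of Theorem \ref{thm:count} uses the averaged van der Corput method of Heath-Brown \cite{HB07}. We use a smooth average, as in Marmon and Vishe \cite{MV}, and two long directions, as in Northey and Vishe \cite{NV}. The difference here is that $\beta$ is integrated over the whole circle before absolute values are taken. This confines each differenced sum to a hyperplane, where it is governed by the Hessian of $C$ bordered by $\nabla Q$. After $C$ is replaced by $C+\ell Q$ for a general linear form $\ell$, this bordered matrix is regular and Theorem \ref{thm:kernel} applies.

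The result remains far from the conjectured range $n\geq6$, and rank $21$ is the limit of the argument as it stands. With $s$ variables and shifts of length $P^\theta$, the estimate for a typical $\alpha$ requires
\[
(s-2)\theta>8\qquad\text{and}\qquad \tfrac14(s-1)(2-\theta)+3-2\theta>10 .
\]
For $s=21$ this says $8/19<\theta<3/7$. For $s=20$ the two conditions are incompatible.

\section{Auxiliary results}

\subsection{Notation}
We write $|\cdot|$ for the Euclidean norm on real vectors and for the maximum norm on $p$-adic vectors. The distance from $t$ to the nearest integer is $\|t\|$, and $e(t)=e^{2\pi it}$. For a polynomial $f$ we put $f_\h(\x)=f(\x+\h)-f(\x)$. Implied constants may depend on $f$, $g$, $\omega$ and $\ve$, and the value of $\ve$ may change from line to line.

A function on a Euclidean space is \emph{$P$-smooth} if it is supported in a ball of radius $O(P)$ and its derivatives of order $j$ are $O_j(P^{-j})$ for all $j\geq0$.

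We use the following standard consequence of B\'ezout's theorem. An affine algebraic set of dimension at most $k$ and total degree $D$ contains at most $DU^k$ points of any product set whose factors have at most $U$ elements.

\subsection{Quadratic exponential sums on a lattice}
Let $\Gamma$ be a lattice of full rank in a Euclidean space of dimension $k$, with dual lattice $\Gamma^*$. Let $B$ be a symmetric endomorphism of this space. The implied constants in this subsection do not depend on $\Gamma$ or $B$. The first lemma is a form of Davenport's shrinking lemma \cite[Chapter 12]{Dav}.

\begin{lemma}\label{lem:shrink}
For $0<Y\leq R\leq P$ we have
\begin{multline*}
\sum_{\substack{\y\in\Gamma\\|\y|\ll R}}\sum_{\m\in\Gamma^*}(1+P|B\y-\m|)^{-2k-1}\\
\ll\Big(\frac RY\Big)^k\#\Big\{(\y,\m)\in\Gamma\times\Gamma^*:|\y|\leq Y,\ |B\y-\m|\leq\frac Y{RP}\Big\}.
\end{multline*}
\end{lemma}

\begin{proof}
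Let $\Lambda$ be the lattice of vectors $(\y/R,P(B\y-\m))$, and let $\lambda_1\leq\dots\leq\lambda_{2k}$ be its successive minima. The number $n(Z)$ of points of $\Lambda$ in the ball of radius $Z$ about the origin satisfies $n(Z)\asymp\prod_i\max\{1,Z/\lambda_i\}$. In particular $n(Z)\ll Z^{2k}n(1)$ for $Z\geq1$, so the left-hand side is $O(n(1))$.

Since $B$ is symmetric, $(R/P)^{1/2}\Lambda$ is self-dual for the standard symplectic form. Mahler's theorem on polar lattices \cite[Chapter VIII]{Cas} gives $\lambda_k\lambda_{k+1}\asymp P/R$, whence $\lambda_{k+1}\gg1$. Thus $n(1)\ll(R/Y)^kn(Y/R)$.
\end{proof}

\begin{lemma}\label{lem:weyl}
Let $w$ be $P$-smooth, and let $\phi$ be a real quadratic polynomial with Hessian $B$. For any coset $\Gamma'$ of $\Gamma$ and any $0<Y\leq P$,
\[
\Big|\sum_{\x\in\Gamma'}w(\x)e(\phi(\x))\Big|^2\ll\frac{P^{2k}}{Y^k\det\Gamma}\,\#\Big\{(\y,\m)\in\Gamma\times\Gamma^*:|\y|\leq Y,\ |B\y-\m|\leq\frac Y{P^2}\Big\}.
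\]
\end{lemma}

\begin{proof}
Expand the square and let $\y\in\Gamma$ be the difference of the two variables, so that $|\y|\ll P$. For fixed $\y$, the phase is linear in $\x$ with frequency $B\y$. By Poisson summation, the sum over $\x$ is
\[
\ll P^k(\det\Gamma)^{-1}\sum_{\m\in\Gamma^*}(1+P|B\y-\m|)^{-2k-1}.
\]
Now apply Lemma \ref{lem:shrink} with $R=P$.
\end{proof}

\section{Proof of Theorem \ref{thm:kernel}}\label{sec:kernel}

Throughout this section $M$ is regular. We first count the $\h$ for which $M(\h)$ degenerates in a prescribed way at a single place. Large primes are treated in Lemma \ref{lem:large} and the remaining places in Lemma \ref{lem:small}. We then combine the places, taking the most degenerate digits first.

For a subspace $V$, let $M(\bt)|_V$ denote the quadratic form $\z\mapsto\z^tM(\bt)\z$ on $V$.

\begin{lemma}\label{lem:rank}
There is a $p_0\geq2$ such that the following holds over any algebraically closed field of characteristic zero or greater than $p_0$. If $\h\neq\0$ and $V\subset\ker M(\h)$, then the linear map $\bt\mapsto M(\bt)|_V$ has rank at least $\dim V$.
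\end{lemma}

\begin{proof}
Regularity says that a certain closed subscheme of $\PP^{s-1}\times\PP^{m-1}$ has no points in characteristic zero. It therefore has none in large characteristic. Hence the forms $M(\bt)|_V$ have no common zero in $\PP(V)$, and this requires at least $\dim V$ independent forms.
\end{proof}

Let $\Omega_p$ be the set of primitive vectors in $\ZZ_p^s$, and let $\Omega_\infty=\{\h\in\RR^s:1/2\leq|\h|\leq1\}$. For a place $v$ and $\h\in\Omega_v$, let $\rho_1,\dots,\rho_m$ be the singular values of $M(\h)$. When $v=p$, these are the $p$-adic absolute values of the elementary divisors. Given a base $b\geq2$, which is a power of $p$ when $v=p$, define
\[
\kappa_j(\h)=\#\{i:\rho_i\leq b^{-j}\}\qquad(j\geq1).
\]
This sequence is non-increasing. We write $\mathcal S(\kappa_1,\dots,\kappa_J)$ for the set of $\h\in\Omega_v$ at which its first $J$ terms take the indicated values.

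The tangent space argument in the next proof is a standard way of bounding rank strata; compare \cite{HB10}.

\begin{lemma}\label{lem:large}
There is a constant $c_0=c_0(M)$ with the following property. Let $p>p_0$, take $b=p$, and let $\h_0\in\mathcal S=\mathcal S(\kappa_1,\dots,\kappa_j)$. Then the vectors $\bt\in\ZZ_p^s$ with $\h_0+p^{j-1}\bt\in\mathcal S$ reduce modulo $p$ into an algebraic set of dimension at most $s-\kappa_j$ and total degree at most $c_0$.
\end{lemma}

\begin{proof}
Suppose first that $j\geq2$. Let $V\subset\FF_p^m$ be the reduction of the module
\[
\{\z\in\ZZ_p^m:M(\h_0)\z\equiv\0\bmod p^{j-1}\}.
\]
Then $\dim V=\kappa_{j-1}$, and $V$ lies in the kernel of $M(\h_0)$ modulo $p$. Choose elements $\ee_i$ of this module which lift a basis of $V$. For $\h=\h_0+p^{j-1}\bt$, the matrix
\[
G(\bt)=\big(p^{1-j}\ee_i^tM(\h)\ee_k\big)_{i,k}\bmod p
\]
represents the form $G(\0)+M(\bt)|_V$ on $V$.

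Let $\h\in\mathcal S$. The solutions of $M(\h)\z\equiv\0\pmod{p^j}$ reduce to a subspace of $V$ of dimension $\kappa_j$. Write such a solution as $\z=\sum_ia_i\ee_i+p\z'$. Since $M(\h)\ee_k\equiv\0\pmod{p^{j-1}}$, we have
\[
0\equiv\z^tM(\h)\ee_k\equiv\sum_ia_i\ee_i^tM(\h)\ee_k\pmod{p^j}.
\]
Thus the reduction of $\z$ lies in the radical of $G(\bt)$, and $G(\bt)$ has corank at least $\kappa_j$.

This last condition is given by minors, so it defines an algebraic set of bounded degree. Take an irreducible component over $\overline{\FF}_p$. Let $\kappa\geq\kappa_j$ be the corank at a general point of the component, and let $V'$ be the radical there. The component lies in the determinantal scheme on which the corank is at least $\kappa$. The tangent space of that scheme at our point is $\{\bt:M(\bt)|_{V'}=0\}$. By Lemma \ref{lem:rank} it has dimension at most $s-\kappa$, as required.

When $j=1$, the vector $\h_0+\bt$ reduces to a non-zero point at which $M$ has corank $\kappa_1$. We apply the same tangent space argument to $M$ itself, on each component other than $\{\0\}$ of the locus of corank at least $\kappa_1$.
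\end{proof}

\begin{lemma}\label{lem:small}
For every place $v$ there is a constant $c_v=c_v(M)$ such that, if $b\geq c_v$, then $\mathcal S=\mathcal S(\kappa_1,\dots,\kappa_J)$ can be covered by
\[
O_{M,v,b}\Big(\prod_{j\leq J}c_vb^{s-\kappa_j}\Big)
\]
balls of radius $b^{-J}$.
\end{lemma}

\begin{proof}
We pass successively from balls of radius $b^{1-j}$ to balls of radius $b^{-j}$. There are at most $2m+2$ indices $j$ for which $j\leq2$ or $\kappa_{j-2}\neq\kappa_j$. At these we subdivide trivially, and the loss is absorbed by the implied constant.

Take any other $j$ and put $\kappa=\kappa_j$. In the rest of the proof, implied constants depend only on $M$ and $v$. For each $\h\in\mathcal S$, exactly $\kappa$ singular values are at most $b^{-j}$, and the others exceed $b^{2-j}$. The spectral theorem, or the Smith normal form, gives a corresponding orthogonal decomposition $V_\h\oplus V_\h'$ with $\dim V_\h=\kappa$. The images of the two summands under $M(\h)$ are also orthogonal.

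Let $\h_0,\h\in\mathcal S$ lie in one ball of radius $b^{1-j}$, and let $\z\in V_{\h_0}$ be a unit vector. Then $|M(\h_0)\z|\ll b^{-j}$, and so $|M(\h)\z|\ll b^{1-j}$. Write $\z=\z_1+\z_2$ with $\z_1\in V_\h$ and $\z_2\in V'_\h$. The gap in the singular values gives $|\z_2|\ll b^{-1}$. Hence
\[
|\z^tM(\h)\z|\leq|\z^tM(\h)\z_1|+|\z_2^tM(\h)\z|\ll b^{-j}.
\]
It follows that $\bt=\h-\h_0$ satisfies $|\bt|\ll b^{1-j}$, and that the form $M(\bt)|_{V_{\h_0}}$ has norm $O(b^{-j})$.

The product of $\Omega_v$ with the Grassmannian of $\kappa$-planes is compact. By Lemma \ref{lem:rank}, the map $\bt\mapsto M(\bt)|_V$ therefore has $\kappa$ singular values bounded away from zero, uniformly for $(\h,V)$ in a neighbourhood of the closed set where $V\subset\ker M(\h)$. If $b$ is large enough, then $(\h_0,V_{\h_0})$ lies in this neighbourhood. So the possible $\bt$ are covered by $O(b^{s-\kappa})$ balls of radius $b^{-j}$.
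\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
Choose $p_1\geq p_0$ with $c_0\leq p_1^\ve$. Call a prime \emph{large} if it exceeds $p_1$, and put $b_p=p$ for such primes. For each of the finitely many other places $v$, choose a base $b_v\geq c_v$ with $c_v\leq b_v^\ve$.

A \emph{level} is a pair $(p,j)$ with $b_p^j\mid q$, or a pair $(\infty,j)$ with $b_\infty^j\leq W$, where $j\geq1$. The \emph{size} of $(v,j)$ is $b_v$. The product of the sizes of all levels is $\asymp qW$.

We view $\h$ as a point of each $\Omega_p$, and $\h/H$ as a point of $\Omega_\infty$. This attaches a number $\kappa$ to every level. At each place these numbers form a monotone sequence in $\{0,\dots,m\}$. There are therefore $O(\tau(q)^m(\log 2W)^m)=O((qW)^\ve)$ possible assignments, where $\tau$ is the divisor function. We fix one of them and consider only the corresponding $\h$.

Order the levels so that $\kappa$ is non-increasing and, at each place, $j$ is increasing. Let $F$ be the continuous function on $[0,\infty)$ with $F(0)=0$ which has slope $\kappa$ on an interval of length $\log b_v$ for each level in turn, and slope $0$ thereafter. Then $F$ is concave, with slopes in $[0,m]$. We claim that
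\begin{equation}\label{eq:two}
\#\{\h\}\ll H^{s+\ve}e^{-F(\log H)}\qquad\text{and}\qquad\nu(\h;q,W,Y)\ll e^{F(\log Y)}.
\end{equation}
The theorem follows from this, since $Y\leq cH^2$ and concavity give $F(\log Y)\leq2F(\log H)+O(1)$.

Given $Z\geq1$, take the longest initial segment of levels whose sizes have product at most $Z$. Write this product as $rr_\infty$, where $r\mid q$ comes from the primes and $r_\infty\leq W$ comes from the real place. Put $U=Z/(rr_\infty)\geq1$. Let $\kappa^*$ be the number attached to the next level, with $\kappa^*=0$ if there is none. Then
\begin{equation}\label{eq:F}
e^{F(\log Z)}=U^{\kappa^*}\prod b_v^{\kappa},
\end{equation}
where the product runs over the segment. If the next level belongs to a large prime $p$, then $U<p$. If it belongs to any other place, then $U\ll1$.

A \emph{cell} is the intersection of a residue class modulo $r$ with a cube of side $O(Z/r_\infty)$. Any two points of a cell differ by $r\bt$ with $|\bt|\ll U$.

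\emph{Counting $\h$.} Take $Z=H$. By Lemmas \ref{lem:large} and \ref{lem:small} and the Chinese remainder theorem, our vectors $\h$ lie in $O(H^\ve\prod b_v^{s-\kappa})$ cells. Each cell contains $O(U^{s-\kappa^*})$ of them. This is clear unless the next level is $(p,j)$ with $p$ large. In that case $p^{j-1}$ exactly divides $r$, and Lemma \ref{lem:large} confines $\bt$ modulo $p$ to an algebraic set of dimension at most $s-\kappa^*$ and bounded degree. Since $U<p$, the bound follows. Together with \eqref{eq:F}, this proves the first part of \eqref{eq:two}.

\emph{Counting $\y$.} Fix $\h$ and take $Z=Y$. Suppose that the segment contains $J$ levels at a prime $p$. The kernel of $M(\h)$ modulo $b_p^J$ has $\prod_i\min\{b_p^J,\rho_i^{-1}\}$ elements. This equals $\prod_{j\leq J}b_p^{\kappa_j}$ when $p$ is large, and is at most a constant times that product for the finitely many other primes.

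At the real place, \eqref{eq:nu} gives $|\w|\ll Y$ and $|M(\h/H)\w|\ll Y/r_\infty$. If $r_\infty=b_\infty^J$, then such $\w$ are covered by
\[
\ll\prod_i\big(1+\min\{r_\infty,\rho_i^{-1}\}\big)\ll\prod_{j\leq J}b_\infty^{\kappa_j}
\]
cubes of side $Y/r_\infty$. Projecting to the first $s$ coordinates, we see that the vectors $\y$ lie in $O(\prod b_v^\kappa)$ cells. If $U\ll1$, the second part of \eqref{eq:two} follows. This includes the case in which there is no next level, because $Y\leq cqW$.

Suppose finally that the next level is $(p,j)$ with $p$ large. Let $G\subset(\ZZ/p^j\ZZ)^s$ be the projection of the kernel of $M(\h)$ modulo $p^j$. As $G$ is a quotient of that kernel, it is generated by $\kappa_1$ elements, and $\#pG\leq p^{\kappa_2+\dots+\kappa_j}$. The reduction of $G$ modulo $p^{j-1}$ is isomorphic to $G/G[p]\cong pG$. So we may replace the factor $p^{\kappa_1+\dots+\kappa_{j-1}}$ in our count of cells by $p^{\kappa_2+\dots+\kappa_j}$.

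Two vectors $\y$ in the same cell differ by an element of $G[p]$ modulo $p^j$, and $\dim G[p]\leq\kappa_1$. Hence each cell contains $O(U^{\kappa_1})$ of them. Since $U<p$ and $\kappa_1\geq\kappa_j$, we have
\[
p^{\kappa_2+\dots+\kappa_j}U^{\kappa_1}\leq p^{\kappa_1+\dots+\kappa_{j-1}}U^{\kappa_j}.
\]
By \eqref{eq:F}, this completes the proof of \eqref{eq:two}.
\end{proof}

\section{Background on a cubic and a quadric}\label{sec:geometry}

\subsection{The bordered Hessian}
Let $C$ and $Q$ be integral forms in $s$ variables which define a smooth complete intersection, with $Q$ non-singular. Let $A$ be the Hessian of $Q$, so that $\nabla Q(\y)=A\y$. Put
\begin{equation}\label{eq:M}
M_1(\h)=\Big(\frac{\partial^2C}{\partial x_i\partial x_j}(\h)\Big)_{i,j},\qquad
M_2(\h)=\begin{pmatrix}M_1(\h)&A\h\\(A\h)^t&0\end{pmatrix}.
\end{equation}
We have $M_1(\h)\y=M_1(\y)\h$ and $M_1(\y)\y=2\nabla C(\y)$.

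It is known that $C$ can be made non-singular by adding a multiple of $Q$; see \cite[Corollary 3.2]{BDH}. We need slightly more.

\begin{lemma}\label{lem:generic}
There is an integral linear form $\ell$ such that $M_1$ and $M_2$ are both regular once $C$ is replaced by $C+\ell Q$.
\end{lemma}

\begin{proof}
Write $C_0$ for the original cubic and $C=C_0+\ell Q$, and identify $\ell$ with its vector of coefficients. It suffices to show that each property holds for $\ell$ in a non-empty Zariski open set.

By Bertini's theorem, the general cubic $C$ is non-singular away from $C_0=Q=0$. It is non-singular along this locus because $\nabla C_0$ and $\nabla Q$ are independent there. Since $\y^tM_1(\bt)\y=2\bt\cdot\nabla C(\y)$, the matrix $M_1$ is then regular.

For $\z=(\y,\mu)$ we have $\z^tM_2(\bt)\z=2\bt\cdot\Psi(\y,\mu)$, where
\[
\Psi(\y,\mu)=\nabla C(\y)+\mu A\y .
\]
If $M_2$ is not regular, there are non-zero $\h$ and $(\y,\mu)$ with
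\begin{equation}\label{eq:irregular}
\Psi(\y,\mu)=\0,\qquad(M_1(\y)+\mu A)\h=\0,\qquad(A\y)\cdot\h=0.
\end{equation}
Here $\y\neq\0$, because $A$ is invertible. Moreover $Q(\y)\neq0$. Otherwise Euler's identity would give $C(\y)=0$, and $\y$ would be a singular point of the intersection. The last two equations in \eqref{eq:irregular} say that $\h$ annihilates the image of the derivative of $\Psi$ at $(\y,\mu)$.

On the open set $Q(\y)\neq0$ of $\CC^s\times\CC$, define
\[
\Phi(\y,\lambda)=-\frac{\nabla C_0(\y)+\lambda A\y}{Q(\y)}\in\CC^s .
\]
Then $\Psi(\y,\mu)=Q(\y)\big(\ell-\Phi(\y,\mu+\ell(\y))\big)$. By generic smoothness, a general $\ell$ is a regular value of $\Phi$. For such $\ell$, the derivative of $\Psi$ is surjective at every zero with $Q(\y)\neq0$. This rules out \eqref{eq:irregular}.
\end{proof}

\subsection{Choice of coordinates}
We return to the setting of Theorem \ref{thm:count}, and from now on we put $s=21$.

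By a partition of unity, we may suppose that $\omega$ is supported in as small a ball as we please about a point $\x_0\neq\0$. If $\x_0$ is not a common zero of $C$ and $Q$, then $\sigma_\infty(\omega)=0$ and $N(P)=0$ for large $P$. So assume that $C(\x_0)=Q(\x_0)=0$.

A general rational subspace $E$ of dimension $s$ has the following three properties.
\begin{itemize}
\item The restrictions of $C$ and $Q$ to $E$ define a smooth complete intersection, by Bertini's theorem.
\item The restriction of $Q$ to $E$ is non-singular, since $\rank Q\geq s$.
\item The differentials of $C$ and $Q$ at $\x_0$ remain independent on $E$.
\end{itemize}
After a change of variables in $\mathrm{GL}_n(\ZZ)$, we may write $\x=(\x',\x'')$ with $\x'\in\ZZ^s$ and $E=\{\x''=\0\}$. We may also arrange that
\begin{equation}\label{eq:jac}
\det\frac{\partial(C,Q)}{\partial(x_1,x_2)}(\x_0)\neq0 .
\end{equation}

Let $A$, $M_1$ and $M_2$ be the matrices \eqref{eq:M} for the restricted forms. Replacing $f$ by $f+\ell g$ changes neither $N(P)$, nor the local densities, nor \eqref{eq:jac}. By Lemma \ref{lem:generic}, we may therefore assume that $M_1$ and $M_2$ are regular.

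All differencing will take place along $E$, and we identify $\h\in\ZZ^s$ with $(\h,\0)$. For fixed $\x''$, the polynomial $f_\h$ is quadratic in $\x'$ with Hessian $M_1(\h)$. The polynomial $g_\h$ equals $A\h\cdot\x'$ plus an integer constant.

\section{Activation of the circle method}\label{sec:circle}

The function $N(P)$ is given by \eqref{eq:circle}, with
\[
S(\alpha,\beta)=\sum_{\x\in\ZZ^n}\omega(\x/P)e(\alpha f(\x)+\beta g(\x)).
\]
Let $\ba=(a_1,a_2)$ run over pairs modulo $q$ with $\gcd(a_1,a_2,q)=1$. The major arcs $\mathfrak M\subset(\RR/\ZZ)^2$ consist of the points $(a_1/q+z_1,\,a_2/q+z_2)$ with
\[
q\leq P^{1/10},\qquad|z_1|\leq P^{-3+1/10},\qquad|z_2|\leq P^{-2+1/10}.
\]
These boxes are disjoint when $P$ is large. Put
\[
S_{q,\ba}=q^{-n}\sum_{\x\bmod q}e\Big(\frac{a_1f(\x)+a_2g(\x)}q\Big),\qquad
I(\gamma_1,\gamma_2)=\int\omega(\x)e(\gamma_1C(\x)+\gamma_2Q(\x))\,d\x .
\]
Splitting $\x$ into residue classes modulo $q$ gives, for $q\leq P$, the usual approximation
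\begin{multline}\label{eq:approx}
S\Big(\frac{a_1}q+z_1,\frac{a_2}q+z_2\Big)\\
=P^nS_{q,\ba}I(P^3z_1,P^2z_2)+O\big(qP^{n-1}(1+P^3|z_1|+P^2|z_2|)\big).
\end{multline}

\subsection{The main term}
We need the following bound, whose proof is postponed to Section \ref{sec:pointwise}.

\begin{lemma}\label{lem:complete}
Write $q=q_1q_2$ with $q_2=\gcd(a_1,q)$. Then
\[
S_{q,\ba}\ll q^\ve\min\{q_1^{-5},q_2^{-21/2}\}.
\]
\end{lemma}

The minimum is at most $q_1^{-10/3}q_2^{-7/2}$, and there are at most $q_1^2q_2$ pairs $\ba$ for given $q_1$ and $q_2$. Hence for $Z\geq1$,
\begin{equation}\label{eq:tail}
\sum_{q>Z}\sum_\ba|S_{q,\ba}|\ll\sum_{q_1q_2>Z}q_1^{-4/3+\ve}q_2^{-5/2+\ve}\ll Z^{-1/3+\ve}.
\end{equation}
So the singular series $\sum_q\sum_\ba S_{q,\ba}$ converges absolutely. By multiplicativity it equals $\prod_p\sigma_p=\mathfrak S$.

By \eqref{eq:jac}, the map $(C,Q)$ is a submersion on the support of $\omega$. The image of the measure $\omega\,d\x$ under this map therefore has a smooth, compactly supported density, whose Fourier transform is $I$. Thus $I$ decays rapidly, and $\int_{\RR^2}I=\sigma_\infty(\omega)$ by Fourier inversion.

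The error term in \eqref{eq:approx} is $O(P^{n-4/5})$ on $\mathfrak M$, and $\mathfrak M$ has measure $O(P^{-9/2})$. Combining these facts with \eqref{eq:tail}, we obtain the following result.

\begin{lemma}\label{lem:major}
We have
\[
\iint_{\mathfrak M}S(\alpha,\beta)\,d\alpha\,d\beta=\mathfrak S\,\sigma_\infty(\omega)P^{n-5}+O(P^{n-5-1/30+\ve}).
\]
\end{lemma}

\section{Exponential sum bounds}\label{sec:sums}

For $1\leq H\leq P$, we measure the rational approximations to $\alpha$ by
\begin{equation}\label{eq:T}
T_H(\alpha)=\min_{q\geq1}\big(q+HP^2\|q\alpha\|\big).
\end{equation}
Dirichlet's theorem gives $T_H(\alpha)\leq2PH^{1/2}$. Taking the least $q$ that attains the minimum, we can write
\begin{equation}\label{eq:az}
\alpha=\frac aq+z,\qquad\gcd(a,q)=1,\qquad T_H(\alpha)=q(1+HP^2|z|).
\end{equation}
We also put
\[
Y_H(\alpha)=\min\big\{T_H(\alpha),\ P^2/T_H(\alpha),\ H^2\big\}\leq P .
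\]

\subsection{The differenced sums}
Suppose that for each $\h\in\ZZ^s$ with $0<|\h|\ll H$ we are given a $P$-smooth function $w_\h$ on $\RR^s$, with constants uniform in $\h$. Suppose that we are also given a real quadratic polynomial $\phi_\h$ with Hessian $\alpha M_1(\h)$, and an integer $c_\h$. Define
\[
E_1(\h)=\sum_{\x\in\ZZ^s}w_\h(\x)e(\phi_\h(\x)),\qquad
E_2(\h)=\sum_{\substack{\x\in\ZZ^s\\A\h\cdot\x=c_\h}}w_\h(\x)e(\phi_\h(\x)).
\]

\begin{lemma}\label{lem:diff}
With $Y=Y_H(\alpha)$, we have
\[
\sum_{0<|\h|\ll H}|E_1(\h)|\ll P^{s+\ve}H^sY^{-(s-1)/2},\qquad
\sum_{0<|\h|\ll H}|E_2(\h)|\ll P^{s-1+\ve}H^sY^{-(s-1)/2}.
\]
\end{lemma}

\begin{proof}
Write $\h=d\h'$, where $\h'$ is primitive and $H'/2<|\h'|\leq H'$ for a power of two $H'$. Then $dH'\leq c_1H$ for some constant $c_1$. Fix $d$ and $H'$.

In the notation of \eqref{eq:az}, write $d\alpha=a'/q'+z'$, where $a'/q'$ is $da/q$ in lowest terms and $z'=dz$. Put $W=1+H'P^2|z'|$. Since $q/d\leq q'\leq q$, we have
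\[
T_H(\alpha)H'/H\ll q'W\ll T_H(\alpha).
\]
Set $Y'=Y(H'/c_1H)^2\leq Y$. Then
\begin{equation}\label{eq:Y}
Y'\ll\min\{q'W,H'^2\}\qquad\text{and}\qquad q'WY'\ll P^2 .
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\sum_{\h'}|E_i(d\h')|\ll P^{s+1-i+\ve}H'^sY'^{-(s-1)/2}\qquad(i=1,2).
\end{equation}
This implies the lemma. Indeed, $Y'^{-(s-1)/2}\ll(H/H')^{s-1}Y^{-(s-1)/2}$, and there are $O(H/H')$ values of $d$ for each of the $O(\log 2P)$ values of $H'$. The claim is trivial if $Y'<1$, so assume that $Y'\geq1$.

We begin with $E_2$. Let $\bb=A\h'/d_0$ be primitive, where $d_0$ is a positive integer. As $\h'$ is primitive, $d_0$ divides $D=|\det A|$. Let $\pi$ be the orthogonal projection onto $\bb^\perp$, and let $\Gamma=\ZZ^s\cap\bb^\perp$. Then $\det\Gamma=|\bb|$ and $\Gamma^*=\pi(\ZZ^s)$. The sum $E_2(d\h')$ is either empty or runs over a coset of $\Gamma$. So Lemma \ref{lem:weyl} gives
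\begin{equation}\label{eq:E2}
|E_2(d\h')|^2\ll P^{2(s-1)}Y'^{-(s-1)}|\bb|^{-1}\mathcal N,
\end{equation}
where $\mathcal N$ counts the pairs $(\y,\m)\in\Gamma\times\Gamma^*$ with
\[
|\y|\leq Y',\qquad|d\alpha\,\pi M_1(\h')\y-\m|\leq Y'/P^2 .
\]

For any such pair, the vector $a'\pi M_1(\h')\y-q'\m$ lies in $\Gamma^*$. By \eqref{eq:Y}, its length is
\[
\ll q'Y'/P^2+q'|z'|H'Y'\ll1 .
\]
There are $O(|\bb|)$ points of $\Gamma^*$ of bounded length. This is because each is the projection of an integer point in a cylinder of bounded radius and length $|\bb|$.

Fix one of these points and take differences of the pairs which give rise to it. Since $\gcd(a',q')=1$, we find that $\mathcal N$ is $O(|\bb|)$ times the number of $\y\in\Gamma$ with
\begin{equation}\label{eq:y}
|\y|\leq2Y',\qquad\pi M_1(\h')\y\in q'\Gamma^*,\qquad|z'\pi M_1(\h')\y|\leq2Y'/P^2 .
\end{equation}

The second condition says that $M_1(\h')\y+\mu\bb\equiv\0\pmod{q'}$ for some $\mu\in\ZZ$. As $\bb\cdot\y=0$, the integer vector $\z=(D\y,\mu D/d_0)$ satisfies $M_2(\h')\z\equiv\0\pmod{q'}$.

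The third condition, together with the trivial bound $|M_1(\h')\y|\ll H'Y'$, gives $|\pi M_1(\h')\y|\ll H'Y'/W$. Write
\[
\pi M_1(\h')\y=M_1(\h')\y+\mu_\infty A\h'.
\]
Then $|\mu_\infty|\ll Y'$, because $|A\h'|\gg H'$. So $\w=D(\y,\mu_\infty)$ satisfies $|\w|\ll Y'$ and $|M_2(\h')\w|\ll H'Y'/W$.

Thus $D\y$ is counted by $\nu(\h';q',W,Y')$ for the matrix $M_2$ and a suitable constant $c$. From \eqref{eq:E2} we obtain
\[
|E_2(d\h')|\ll P^{s-1}Y'^{-(s-1)/2}\nu(\h';q',W,Y')^{1/2}.
\]
By \eqref{eq:Y} we may apply Theorem \ref{thm:kernel}, which gives \eqref{eq:claim} for $i=2$.

For $E_1$ we take $\Gamma=\Gamma^*=\ZZ^s$ and let $\pi$ be the identity. Now $\Gamma^*$ has $O(1)$ points of bounded length. Each $\y$ satisfying \eqref{eq:y} is counted by $\nu$ for the matrix $M_1$, with $\z=\w=\y$. Hence $|E_1(d\h')|\ll P^sY'^{-s/2}\nu^{1/2}$. Since $Y'\geq1$, Theorem \ref{thm:kernel} again gives \eqref{eq:claim}.
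\end{proof}

\subsection{Pointwise bounds}\label{sec:pointwise}
Let $L=L(\alpha)=T_P(\alpha)$, and let $a$, $q$ and $z$ be as in \eqref{eq:az} with $H=P$. Define
\[
K=K(\alpha,\beta)=\min_{d\geq1}\big(d+P^2\|dq\beta\|/L\big).
\]
The second bound below comes from shifting by multiples of $q$, as in \cite[Section 4]{BDH} and \cite[Lemma 6.1]{BH17}.

\begin{lemma}\label{lem:point}
Let $\omega$ be any smooth compactly supported weight, and suppose that $L\leq P$. Then
\[
S(\alpha,\beta)\ll P^{n+\ve}L^{-5}\qquad\text{and}\qquad S(\alpha,\beta)\ll P^n\min\{K,P/L\}^{-21/2}.
\]
\end{lemma}

\begin{proof}
For the first bound, fix $\x''$ and square the sum over $\x'$. The difference $\h=\0$ contributes $O(P^s)$. The other differences give sums $E_1(\h)$ with $H=P$, and $Y_P(\alpha)=L$. By Lemma \ref{lem:diff}, the square is $O(P^s+P^{2s+\ve}L^{-10})$. We then sum trivially over $\x''$.

For the second bound, put $R=P/L$ and let $\psi(\x)$ denote the summand of $S(\alpha,\beta)$. Average over the shifts $\h=q\bt$ with $\bt\in\ZZ^s\cap[0,R)^s$, noting that $qR\leq P$. Cauchy's inequality gives
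\[
|S(\alpha,\beta)|^2\ll P^nR^{-s}\sum_{|\bt|\ll R}\Big|\sum_\x\psi(\x+q\bt)\overline{\psi(\x)}\Big|.
\]
Since $q$ divides $f_\h(\x)$, we have $e(\alpha f_\h(\x))=e(zf_\h(\x))$. Moreover $|z||\h|P^2\ll q|z|P^3/L\leq1$. So this factor can be absorbed into a $P$-smooth weight.

The remaining phase is linear in $\x'$, with frequency $\beta qA\bt$. Poisson summation in $\x'$ and Lemma \ref{lem:shrink} show that, for any $0<Y\leq R$,
\[
|S(\alpha,\beta)|^2\ll P^{2n}Y^{-s}\,\#\big\{(\bt,\m)\in\ZZ^{2s}:|\bt|\leq Y,\ |\beta qA\bt-\m|\leq YL/P^2\big\}.
\]
Take $Y=c_2\min\{K,R\}$ for a small constant $c_2>0$. If a pair with $\bt\neq\0$ were counted, a non-zero coordinate of $A\bt$ would give an integer $1\leq d\ll Y$ with $\|dq\beta\|\leq YL/P^2$. This would force $K\ll Y$, which is impossible when $c_2$ is small. So only $(\0,\0)$ is counted, and the bound follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:complete}]
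We may assume that $q\geq2$. Take $P=q^{12}$, $(\alpha,\beta)=(a_1/q,a_2/q)$, and a fixed weight $\omega$ with $\int\omega=1$.

The denominator of $\alpha$ is $q_1$, so $L=q_1$. We have $q_1\beta=a_2/q_2$ and $\gcd(a_2,q_2)=1$, so $K=q_2\leq P/L$. By \eqref{eq:approx},
\[
S_{q,\ba}=P^{-n}S(\alpha,\beta)+O(q^{-11}).
\]
The result now follows from Lemma \ref{lem:point}.
\end{proof}

\subsection{A mean square bound}
We now use \eqref{eq:jac} and the small support of $\omega$.

\begin{lemma}\label{lem:mean}
Let $P$ be large, let $1\leq H\leq P$, and put $\eta=(HP^2)^{-1}$. For any $\alpha_0\in\RR$,
\[
\int_{\alpha_0-\eta}^{\alpha_0+\eta}\int_0^1|S(\alpha,\beta)|^2\,d\beta\,d\alpha\ll\eta P^{2n+\ve}\Big(\frac HP\Big)^2\big(H^{-21}+P^{-1}Y_H(\alpha_0)^{-10}\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the set of $\h\in\ZZ^s$ with $0\leq h_1,h_2<P$ and $0\leq h_i<H$ for $i\geq3$. Thus $\#\mathcal H\asymp P^2H^{s-2}$. With $\psi$ again denoting the summand of $S(\alpha,\beta)$, Cauchy's inequality gives
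\[
|S(\alpha,\beta)|^2\ll\frac{P^n}{(\#\mathcal H)^2}\sum_\x\Big|\sum_{\h\in\mathcal H}\psi(\x+\h)\Big|^2
=\frac{P^n}{(\#\mathcal H)^2}\sum_\h r(\h)\sum_\x\psi(\x+\h)\overline{\psi(\x)}.
\]
Here $r(\h)\leq\#\mathcal H$ is the number of ways of writing $\h$ as a difference of two elements of $\mathcal H$.

Fix a Schwartz function $\varphi\geq0$, with $\varphi\geq1$ on $[-1,1]$, such that $\widehat\varphi(t)=\int\varphi(u)e(ut)\,du$ has compact support. Multiply the last inequality by $\varphi((\alpha-\alpha_0)/\eta)$ and integrate over $\alpha\in\RR$ and $\beta\in[0,1]$. The integral in the lemma is then
\begin{equation}\label{eq:vdc}
\ll\frac{\eta P^n}{\#\mathcal H}\sum_{\h\in\mathcal H-\mathcal H}\Big|\sum_{\substack{\x\in\ZZ^n\\g_\h(\x)=0}}\omega\Big(\frac{\x+\h}P\Big)\overline{\omega\Big(\frac\x P\Big)}\,\widehat\varphi(\eta f_\h(\x))\,e(\alpha_0f_\h(\x))\Big|.
\end{equation}

In a non-zero term we have $f_\h(\x)\ll HP^2$ and $g_\h(\x)=0$. Also $\x/P$ and $(\x+\h)/P$ both lie in our small ball about $\x_0$. By the mean value theorem,
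\[
\big(P^{-2}f_\h(\x),\,P^{-1}g_\h(\x)\big)^t=J\,(h_1,h_2)^t+O(H),
\]
where $J$ is a $2\times2$ matrix close to the invertible matrix in \eqref{eq:jac}. Hence $h_1,h_2\ll H$, and only $|\h|\ll H$ contribute to \eqref{eq:vdc}.

The term $\h=\0$ contributes $O(P^n)$ to the sum over $\h$. For $0<|\h|\ll H$, the derivatives of $\eta f_\h(\x)$ of order $j$ are $O(P^{-j})$ when $|\x|\ll P$. So the weight in \eqref{eq:vdc} is $P$-smooth. For each of the $O(P^{n-s})$ values of $\x''$, the sum over $\x'$ is therefore of the form $E_2(\h)$.

By Lemma \ref{lem:diff}, the non-zero $\h$ contribute $O(P^{n-1+\ve}H^sY_H(\alpha_0)^{-10})$ in total. Inserting these estimates in \eqref{eq:vdc} proves the lemma.
\end{proof}

\section{Minor arcs bound and proof of Theorem \ref{thm:count}}\label{sec:minor}

In view of Lemma \ref{lem:major}, it remains to show that
\begin{equation}\label{eq:minor}
\iint_{(\RR/\ZZ)^2\setminus\mathfrak M}|S(\alpha,\beta)|\,d\alpha\,d\beta\ll P^{n-5-1/80+\ve}.
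\end{equation}
We divide the values of $\alpha$ according to the size of $L(\alpha)$.

\subsection{The range $L(\alpha)>P^{11/20}$}
For $1\leq H\leq P$ and $U\geq1$, let
\[
\mathcal A(H,U)=\{\alpha\in[0,1]:U<T_H(\alpha)\leq2U\},
\]
and put $\eta=(HP^2)^{-1}$. Every point of this set lies within $2U\eta/q$ of a fraction with denominator $q\leq2U$. The set can therefore be covered by
\[
\ll\sum_{q\leq2U}q\cdot\frac Uq\ll U^2
\]
intervals of radius $\eta$, each centred at one of its points. At such a centre we have $Y_H\gg\min\{U,P^2/U,H^2\}$.

Apply Cauchy's inequality and Lemma \ref{lem:mean} on each interval. Since $\eta H/P=P^{-3}$, we obtain
\begin{align}
\int_{\mathcal A(H,U)}\int_0^1|S|\,d\beta\,d\alpha
&\ll P^{n-3+\ve}U^2\Big(H^{-21/2}+P^{-1/2}\min\{U,P^2/U,H^2\}^{-5}\Big)\notag\\
&\ll P^{n-5+\ve}\Big(\frac{P^2U^2}{H^{21/2}}+\frac{P^{3/2}}{U^3}+\frac{U^7}{P^{17/2}}+\frac{P^{3/2}U^2}{H^{10}}\Big).\label{eq:four}
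\end{align}

First take $H=H_0=P^{17/40}$, and consider those $\alpha$ with $T_{H_0}(\alpha)>P^{11/20}$. Dirichlet's theorem confines us to $P^{11/20}\leq U\leq2P^{97/80}$. The four terms in the bracket in \eqref{eq:four} are then
\[
O(P^{-3/80}),\qquad O(P^{-3/20}),\qquad O(P^{-1/80}),\qquad O(P^{-13/40}),
\]
respectively. Summing over dyadic $U$, we see that these $\alpha$ make an acceptable contribution to \eqref{eq:minor}.

Each remaining $\alpha$ satisfies
\[
L(\alpha)=T_P(\alpha)\leq(P/H_0)\,T_{H_0}(\alpha)\leq P^{9/8}.
\]
For those with $L(\alpha)>P^{11/20}$, we use \eqref{eq:four} with $H=P$ and $P^{11/20}\leq U\leq P^{9/8}$. Every term in the bracket is now $O(P^{-3/20})$, which is again acceptable.

\subsection{The range $L(\alpha)\leq P^{11/20}$}
The set of $\alpha\in[0,1]$ with $L(\alpha)\leq L_0$ has measure $O(L_0^2P^{-3})$. For each such $\alpha$, the set of $\beta\in[0,1]$ with $K(\alpha,\beta)\leq K_0$ has measure $O(K_0^2L_0P^{-2})$.

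By the second bound of Lemma \ref{lem:point}, the points with $K>P/L$ contribute
\[
\ll P^{11/10-3}\cdot P^{n}\big(P^{9/20}\big)^{-21/2}=P^{n-53/8},
\]
which is acceptable.

We split the points with $K\leq P/L$ into dyadic ranges $L\asymp L_0$ and $K\asymp K_0$. Using both bounds of Lemma \ref{lem:point}, we see that one such range contributes
\begin{equation}\label{eq:prune}
\ll P^{n-5+\ve}L_0^3K_0^2\min\{L_0^{-5},K_0^{-21/2}\}\leq P^{n-5+\ve}L_0^{-1/3}K_0^{-3/2}.
\end{equation}

Suppose that $L,K\leq P^{1/20}$, and let $q$ and $d$ be the integers which attain the minima defining $L$ and $K$. Then $dq\leq P^{1/10}$. Also $\alpha$ and $\beta$ lie within $LP^{-3}$ and $KLP^{-2}$, respectively, of fractions with denominator $dq$. Hence $(\alpha,\beta)\in\mathfrak M$.

Outside $\mathfrak M$ we therefore have $\max\{L_0,K_0\}\gg P^{1/20}$, and \eqref{eq:prune} is $O(P^{n-5-1/60+\ve})$. This proves \eqref{eq:minor}, and with it Theorem \ref{thm:count}. \qed

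\subsection{Proof of Corollary \ref{cor}}
The hypotheses give $\rank Q\geq21$. Suppose that $X$ is everywhere locally soluble. Choose a non-zero real zero $\x_\infty$, and a primitive zero $\x_p\in\ZZ_p^n$ for every prime $p$.

Let $k$ be any positive integer, and choose $\bb\in\ZZ^n$ with $\bb\equiv\x_p\pmod{k\ZZ_p}$ for all $p\mid k$. The polynomials
\[
f(\x)=C(\bb+k\x),\qquad g(\x)=Q(\bb+k\x)
\]
have the non-singular zero $(\x_p-\bb)/k\in\ZZ_p^n$ for every $p$. By Hensel's lemma each $\sigma_p$ is positive, and absolute convergence gives $\mathfrak S>0$.

Take $\omega\geq0$ supported near $\x_\infty$, with $\omega(\x_\infty)>0$. Then $\sigma_\infty(\omega)>0$. Theorem \ref{thm:count} now produces integer zeros of $C$ and $Q$ which are congruent to $\bb$ modulo $k$, and whose direction is arbitrarily close to that of $\x_\infty$. This proves the Hasse principle and weak approximation.

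Next take $f=C$ and $g=Q$, and let $\mathcal B$ be the unit ball of the norm which defines the height. By homogeneity, the boundary of $\mathcal B$ is a null set for the measure $\sigma_\infty$. We may therefore approximate the indicator function of $\mathcal B\setminus\frac12\mathcal B$ from above and below by smooth weights, and apply Theorem \ref{thm:count}. Summing over dyadic shells and using M\"obius inversion gives the asymptotic formula, with
\[
c_X=\frac{\mathfrak S\,\sigma_\infty(\mathbf 1_{\mathcal B})}{2\zeta(n-5)}.
\]

Finally, $Q$ vanishes on a subspace of $\QQ_p^n$ of dimension at least $(n-4)/2$, for every prime $p$. When $n\geq23$, this dimension is at least $10$. Every cubic form over $\QQ_p$ in at least $10$ variables has a non-trivial zero, by the theorem of Dem'yanov \cite{Dem} and Lewis \cite{Lew}. So $X(\QQ_p)\neq\emptyset$ for all $p$, and the last assertion follows from the Hasse principle. \qed

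\end{document}
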